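# MUKAI'S THEOREM FOR SYMPLECTIC VARIETIES OF ANY DIMENSION

Claude

*Autonomous unpublished manuscript*

**Introduction.** Our goal is to carry Mukai's construction of symplectic moduli spaces from $K3$ surfaces to symplectic varieties of arbitrary dimension, allowing singularities both in the varieties and in the sheaves. On a $K3$ surface the moduli spaces of stable sheaves are symplectic [M], in favorable cases they are completely integrable, and they follow the surface as it deforms. Donagi, Ein and Lazarsfeld [DEL] related one of these integrable systems to Hitchin's, and they ended by asking when such structures survive in higher dimensions.

Some hypothesis on the sheaves is needed. We use O'Grady's topological condition of *modularity* [OG1], which is automatic on a surface. For vector bundles with a hyperholomorphic connection on a smooth variety, Kobayashi [Ko] and Verbitsky [V1] put a symplectic form on the smooth part of the moduli space. These spaces are in general not compact, and a symplectic form on an open set says little about the birational type: every surface with $p_g>0$ has one. Symplectic compactifications have been found in particular cases by Bottini and by O'Grady; see [OG2], [OG3], [BMS]. Verbitsky [V2] also showed how to move reflexive sheaves along twistor lines. But we have found no general result in the literature on the moduli of modular sheaves that are not locally free, or on modular sheaves over singular varieties.

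We consider a projective primitive symplectic variety $X$ with $\mathbf Q$-factorial terminal singularities and $b_2\ge5$. We assume that the deformations of $X$ preserving its Néron–Severi group form a family of positive dimension, and that $X$ is very general in this family. Let $M$ be *any* irreducible component of a moduli space of stable reflexive modular sheaves on $X$. After preliminaries in §1, we construct in §2 a compactification $N$ of its normalization. We then prove three things.

* $N$ is a projective symplectic variety, its boundary has codimension at least two, and its Donaldson polynomial is a multiple of a power of the Beauville–Bogomolov form (Theorem 3.1). In particular $M$ has even dimension and Kodaira dimension zero.
* A Lagrangian fibration of $X$ makes $N$, for suitable polarizations, into an algebraically completely integrable system (Theorem 4.1).
* In degree zero, the general sheaf of $M$ follows every small deformation of $X$ along which its first Chern class stays of type $(1,1)$ (Theorem 5.1). This is a version for singular varieties of Verbitsky's deformation theorem.

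Nothing is assumed about obstruction groups, and no metrics or twistor spaces appear. The idea is to specialize $X$ until it acquires an automorphism of positive entropy that does not move the polarization across any wall. This automorphism acts on $N$, and an eigenvalue count shows that its periodic subvarieties have even dimension. A boundary divisor, or a divisor along which Mukai's form degenerates, would be periodic, and so cannot exist.

Several ingredients are borrowed. The walls are O'Grady's [OG1]. The compactification is that of Le Potier and Li (see [HL], Ch. 8), extended to higher-dimensional manifolds by Greb and Toma [GT]. The automorphisms are produced as in Amerik and Verbitsky [AV]. The use of a large monodromy group to constrain Donaldson polynomials goes back to [FMM]. Bakker and Lehn [BL] replaced twistor arguments by arithmetic ones in their proof of the Torelli theorem.

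We work over $\mathbf C$. Stability always means slope stability. A *symplectic variety* is a normal variety whose smooth locus carries a symplectic form that extends holomorphically to a resolution.

## §1. Modular Sheaves and their Moduli

Throughout, $X$ is a projective symplectic variety of dimension $2n$ which is *primitive*: $H^1(X,\mathcal O_X)=0$, and the symplectic form $\sigma$ spans $H^0(X_{\rm reg},\Omega^2)$. We assume that $X$ is $\mathbf Q$-factorial and terminal, and that $b_2(X)\ge5$. All projective hyperkähler manifolds of the known types qualify.

We refer to [BL] for the following facts. The group $H^2(X,\mathbf Q)$ carries a pure Hodge structure and an integral quadratic form $q$ of signature $(3,b_2-3)$, with
$$\int_X\alpha^{2n}=c_X\,q(\alpha)^n,\qquad c_X>0. \tag{1.1}$$
The singular locus of $X$ has codimension at least four. Fix a resolution $\tilde X\to X$ which is an isomorphism over $X_{\rm reg}$. Then $H^2(\tilde X,\mathbf Q)$ is the direct sum of $H^2(X,\mathbf Q)$ and the span of the exceptional divisors. Let $\Lambda\subset H^2(X,\mathbf Q)$ be the projection of $H^2(\tilde X,\mathbf Z)$, and let $NS$ be the rational Néron–Severi space of $X$. The classes of Weil divisors form the lattice $\Lambda\cap NS$. The class group ${\rm Cl}(X)$ is finitely generated and contains ${\rm Pic}(X)$ with finite index.

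Let $E$ be a torsion-free sheaf of rank $r$. Extend $E|_{X_{\rm reg}}$ to a coherent sheaf on $\tilde X$, and let $\Delta(E)=c_1^2-2r\,{\rm ch}_2$ be the discriminant of the extension. For $\alpha\in H^2(X,\mathbf C)$ the product $\Delta(E)\alpha^{2n-2}$ is independent of the extension, because $\alpha^{2n-2}$ vanishes on the singular locus. Following O'Grady, we call $E$ *modular with constant $\delta$* if
$$\int\Delta(E)\,\alpha^{2n-2}=\delta\,q(\alpha)^{n-1}\qquad\text{for all }\alpha\in H^2(X,\mathbf C).$$

Singular sheaves of this kind arise naturally. The slices of Markman's sheaf on the square of a Hilbert scheme [Mk] are examples. So are direct images of modular bundles with invariant $c_1$ under finite symplectic quotients that are étale in codimension three.

For a subsheaf $F\subset E$ put
$$\xi(F)=r\,c_1(F)-{\rm rk}(F)\,c_1(E)\in\Lambda\cap NS.$$
By (1.1), $E$ is semistable for an ample class $h$ exactly when $q(\xi(F),h)\le0$ for all $F$.

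Fix $r$ and $\delta$, and set $W=(2n-1)r^2\delta/(4c_X)$. A *wall* is a hyperplane $\xi^\perp$ with $\xi\in\Lambda\cap NS$ and $-W\le q(\xi)<0$. The walls are locally finite in the ample cone, and they cut it into open convex *chambers*. The next lemma is O'Grady's when $X$ is smooth.

**Lemma 1.2.** *Let $E$ be torsion-free of rank $r$ and modular with constant $\delta$, and let $h$ be a rational class in a chamber.*

*(i) If $E$ is $h$-semistable and $q(\xi(F),h)=0$, then $\xi(F)=0$.*

*(ii) The stability and the semistability of $E$ depend only on the chamber of $h$.*

*Proof.* For the moment let $h$ be any rational ample class for which $E$ is semistable. Suppose that $\xi=\xi(F)$ is non-zero and orthogonal to $h$. Saturating $F$ does not change $\xi$, so we may assume that $F$ and $G=E/F$ are torsion-free and semistable, of ranks $s$ and $t$. Restrict them to a general complete intersection surface of high degree. This surface is smooth, and the restrictions are semistable by Flenner's theorem ([HL], Ch. 7). Thus $F$ and $G$ satisfy Bogomolov's inequality. Now
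$$\frac{\Delta(E)}r=\frac{\Delta(F)}s+\frac{\Delta(G)}t-\frac{\xi^2}{rst},\qquad \int\xi^2h^{2n-2}=\frac{c_X}{2n-1}\,q(\xi)\,q(h)^{n-1}.$$
Hence $q(\xi)\ge-W$. Also $q(\xi)<0$, since $NS$ is hyperbolic. So $h$ lies on a wall, and (i) follows.

Suppose that $E$ is semistable for $h$ but not for another rational class $h'$ of the same chamber. By Grothendieck's lemma the saturated subsheaves with $q(\xi(F),h')>0$ are bounded, so they give finitely many classes $\xi(F)$. At the first point of the segment from $h$ to $h'$ orthogonal to one of these classes, $E$ is still semistable. That point is rational, so it lies on a wall, which is absurd. The assertion about stability now follows from (i). ∎

Fix a chamber $\mathcal C$, a rational class $h\in\mathcal C$, and a determinant in ${\rm Cl}(X)$. Let $\mathfrak M$ be the moduli space of $h$-stable reflexive sheaves of rank $r$, with this determinant, which are modular with constant $\delta$. These sheaves are bounded ([L], Theorem 4.4), since the first three coefficients of their Hilbert polynomials are fixed. So $\mathfrak M$ is open in a finite union of Simpson's projective moduli spaces. From now on $M$ denotes an irreducible component of $\mathfrak M$ with its reduced structure, and $M^\nu$ its normalization.

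## §2. The Compactification

We need the Donaldson–Uhlenbeck space of $M$ when $X$ is singular, and we need to know that it depends only on the chamber. We therefore give the construction in full.

Let $Y$ be a smooth projective variety. By a *family* we mean a $Y$-flat sheaf $\mathcal E$ on $Y\times X$ whose fibres are torsion-free, $h$-semistable and modular, with the invariants fixed above. Let $p$ be the projection to $Y$. Define $\mu_Y:H^2(X,\mathbf Q)\to H^2(Y,\mathbf Q)$ by
$$p_*\big(\Delta(\mathcal E)\,\alpha^{2n-1}\big)=q(\alpha)^{n-1}\mu_Y(\alpha).$$
To see that this makes sense, let $\sum\eta_i\otimes\xi_i$ be the component of $\Delta(\mathcal E)$ in $H^2(Y)\otimes H^2(X)$. Then (1.1) gives
$$\mu_Y(\alpha)=c_X\sum q(\xi_i,\alpha)\,\eta_i.$$
Thus $\mu_Y$ is a morphism of Hodge structures. It commutes with pull-back of families, and it is unchanged when $\mathcal E$ is tensored by a line bundle.

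The class $\mu_Y(\sigma)$ is a holomorphic two-form on $Y$. For smooth $X$ it is, up to a constant, Mukai's form, given by the Yoneda product and the trace (cf. [HL], Ch. 10). We will not use this description.

**Lemma 2.1.** *Let $\mathcal E,\mathcal E'$ be families over $Y$ such that $\mathcal E_y$ and $\mathcal E'_y$ are stable and isomorphic for general $y$. Then $\mu_Y$ and $\mu_Y'$ agree on $\sigma$ and on $NS$.*

*Proof.* The families are isomorphic over a dense open set $U\subset Y$. A holomorphic two-form whose class vanishes on $U$ is zero, which settles the case of $\sigma$.

For $NS$ it suffices to compare degrees on curves meeting $U$, so let $Y$ be a curve. After twisting by a line bundle from $Y$ we may assume $\mathcal E'\subset\mathcal E$. Let $t$ be a local parameter at a point $y\notin U$, and set
$$\mathcal G_i=\mathcal E'\cap t^i\mathcal E,\qquad F_i=\mathcal G_i/\mathcal G_{i+1}\subset\mathcal E_y\qquad(i\ge0).$$
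The exact sequence
$$0\to\mathcal E'/\mathcal G_i\xrightarrow{\ t\ }\mathcal E'/\mathcal G_{i+1}\to\mathcal E'/(t\mathcal E'+\mathcal G_{i+1})\to0$$
shows that $F_i$ has the same rank and first Chern class as a quotient of $\mathcal E'_y$. Both fibres are semistable, so $q(\xi(F_i),h)=0$. By Lemma 1.2, $\xi(F_i)=0$.

Near $y$, the sheaf $\mathcal E/\mathcal E'$ has a filtration with quotients $\mathcal E_y/F_i$. Therefore $y$ contributes $2[y]\times\sum\xi(F_i)=0$ to $\Delta(\mathcal E)-\Delta(\mathcal E')$. ∎

If $f:X\to P$ is a Lagrangian fibration, the pull-back $\ell$ of an ample class on $P$ satisfies $q(\ell)=0$. We call $\mathcal C$ *suitable* for $f$ if $\ell$ lies in its closure. As on an elliptic surface, suitable chambers exist: if $h_0$ is ample and on no wall, then $h_0+t\ell$ stays in a single chamber for $t\gg0$.

**Lemma 2.2.** *Let $\alpha$ be a rational class in $\mathcal C$, or the class $\ell$ of a Lagrangian fibration for which $\mathcal C$ is suitable. Then for every family, a positive multiple of $\mu_Y(\alpha)$ is the class of a base-point free line bundle.*

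*Proof.* In the first case let $H_1=\dots=H_{2n-1}$ be a very ample multiple of $\alpha$. In the second let $H_1=\dots=H_n$ be the pull-back of a very ample bundle on $P$, and let the remaining $H_i$ be a very ample multiple of $h$. By (1.1), the class of
$$\lambda=p_*\big(\Delta(\mathcal E)\,H_1\cdots H_{2n-1}\big)\in{\rm Pic}(Y)_{\mathbf Q}$$
is a positive multiple of $\mu_Y(\alpha)$. It suffices to find, for each $y\in Y$, an effective divisor missing $y$ which is $\mathbf Q$-linearly equivalent to a positive multiple of $\lambda$.

Let $C\subset X_{\rm reg}$ be a general complete intersection of large multiples of the $H_i$. By Flenner's theorem, $\mathcal E_y$ restricts to a semistable bundle on each component of $C$. In the second case one applies this theorem on a general fibre of $f$. The sheaf $\mathcal E_y$ is semistable there, since otherwise the relative Harder–Narasimhan filtration would give a subsheaf with $q(\xi(F),\ell)>0$, and this is impossible for $\ell\in\overline{\mathcal C}$.

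By Faltings [F] there is a bundle $G$ on $C$, which we may take to have constant rank $R>0$, with
$$H^*(C,\mathcal E_y\otimes G)=0.$$
By Bertini, the equations of $C$ form a regular sequence on $\mathcal E$, and $\mathcal E|_{Y\times C}$ is torsion-free. It is therefore flat over $Y$ outside codimension two. So the inverse determinant of $Rp_*(\mathcal E|_{Y\times C}\otimes G)$ has a canonical regular section, which is non-zero at $y$. Call its divisor $\Theta$.

Since $H^1(\tilde X,\mathcal O)=0$, the determinant of $\mathcal E|_{Y\times C}$ is an exterior product of line bundles. Using $\chi(C,\mathcal E_y\otimes G)=0$ on each component, Grothendieck–Riemann–Roch then gives
$$\Theta\sim_{\mathbf Q}\frac R{2r}\,p_*\Delta(\mathcal E|_{Y\times C}).$$
This is a positive multiple of $\lambda$. ∎

**Lemma 2.3.** *Let $Y$ be a curve, and suppose that the general member of the family lies in $\mathfrak M$. Then $\deg\mu_Y(h)=0$ if and only if the general members are all isomorphic.*

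*Proof.* If they are isomorphic, compare with a constant family by Lemma 2.1.

Conversely, assume that the degree is zero, and take general points $y,y'$. Choose $C$ as above, using hypersurfaces of successively large degrees. Then $\mathcal E_y|_C$ and $\mathcal E_{y'}|_C$ are stable ([L], Theorem 5.2, applied on $\tilde X$). Since the two sheaves are reflexive, the Enriques–Severi–Zariski lemma lets us arrange also that every homomorphism between their restrictions extends to $X$.

The divisor $\Theta$ has degree zero, so it is empty. Hence every member of the family restricts to a semistable bundle on $C$. The theta bundle is ample on the moduli space of semistable bundles with fixed determinant, so the classifying map from $Y$ is constant. Thus $\mathcal E_y|_C\cong\mathcal E_{y'}|_C$. This gives a non-zero map $\mathcal E_y\to\mathcal E_{y'}$, which is an isomorphism by stability and reflexivity. ∎

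Call a family $(Y,\mathcal E)$ a *model* of $M$ if its general member lies in $M$ and the classifying map $Y\dashrightarrow M$ is dominant and generically finite.

**Proposition 2.4.** *Models exist. Moreover there are*

* *a normal projective variety $N$ containing $M^\nu$ as a dense open set,*
* *a linear map $\mu:NS\to N^1(N)_{\mathbf Q}$ taking the rational classes of $\mathcal C$ to ample classes,*
* *a two-form $\tau$ which is holomorphic on every resolution of $N$,*

*with the following property. For every model, the classifying map extends to a morphism $\phi:Y\to N$ with $\mu_Y|_{NS}=\phi^*\mu$ and $\mu_Y(\sigma)=\phi^*\tau$.*

*Among normal projective varieties birational to $M$, the variety $N$ is characterized by this condition: for one model, the classifying map is a morphism and $\mu_Y(h)$ is the pull-back of an ample class.*

*Proof.* The closure $\overline M$ of $M$ in Simpson's space is a GIT quotient of a subvariety of a Quot scheme by a special linear group, and it has stable points. Kirwan's partial desingularization [Ki], [ER] replaces the quotient stack by a proper Deligne–Mumford stack mapping to it. Take a finite cover of this stack by a scheme, and a smooth projective model of that cover. We obtain a model whose classifying map is a morphism $\pi:Y\to\overline M$. Passing to an equivariant resolution of the Galois closure, we may assume that a finite group $\Gamma$ acts on $Y$ with $\mathbf C(Y)^\Gamma=\mathbf C(M)$.

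Let $\psi:Y\to N'$ be the contraction with connected fibres defined by $\mu_Y(h)$. For a curve $K\subset Y$, the linear function $\alpha\mapsto\mu_Y(\alpha)\cdot K$ is non-negative on the open cone $\mathcal C$. Therefore
$$\mu_Y(h)\cdot K=0\quad\Longrightarrow\quad\mu_Y(\alpha)\cdot K=0\ \text{ for all }\alpha\in NS. \tag{2.5}$$
So all rational classes of $\mathcal C$ define the same contraction.

By Lemma 2.1 the classes $\mu_Y(\alpha)$, $\alpha\in NS$, and the form $\mu_Y(\sigma)$ are $\Gamma$-invariant. Hence $\Gamma$ acts on $N'$, and these objects descend to $N=N'/\Gamma$. This defines $\mu$ and $\tau$. The form $\tau$ has no poles on a resolution of $N$, because its pull-back to $Y$ has none.

Put $Y^0=\pi^{-1}(M)$. By Lemma 2.3, a curve meeting $Y^0$ is contracted by $\psi$ if and only if it is contracted by $\pi$. So $Y^0$ is a union of fibres of $\psi$, and the open set $\psi(Y^0)$ is the Stein factorization of $Y^0\to M$. Its quotient by $\Gamma$ is $M^\nu$.

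Given another model $Y_1$, choose a smooth projective $Y_2$ which dominates $Y$ and $Y_1$ over $M$, and apply Lemma 2.1 on $Y_2$. Every curve contracted in $Y_1$ is then contracted in $N$. So the graph of $Y_1\dashrightarrow N$ is finite over $Y_1$, and the map is a morphism. The two formulas also follow from Lemma 2.1.

Finally, if $N_1$ satisfies the last condition of the statement, the image of the model in $N\times N_1$ is finite and birational over both factors. ∎

## §3. The Symplectic Structure

We first make precise the generality assumption on $X$. By the local Torelli theorem [BL], the base $D$ of the universal locally trivial deformation of $X$ is a neighborhood of $[\sigma]$ in the quadric
$$\{q=0\}\subset\mathbf P\big(H^2(X,\mathbf C)\big).$$
The fibres $X_z$ are again $\mathbf Q$-factorial, terminal and primitive symplectic, and they have a simultaneous resolution. We identify their cohomology groups, and their lattices $\Lambda$, with those of $X$.

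Let $T=NS^\perp$ and $Z=D\cap\mathbf P(T_{\mathbf C})$. Thus $Z$ parametrizes the deformations preserving $NS$. We take it connected, and shrink it freely. The family over $Z$ is projective, so it is induced by a holomorphic map from $Z$ to a Hilbert scheme. Let $V$ be the smallest closed subvariety defined over $\overline{\mathbf Q}$ which contains the image.

We call $X$ *generic* if $\dim Z\ge1$ and, for some such map, $[X]$ lies on no proper closed subvariety of $V$ defined over $\overline{\mathbf Q}$. The first condition says that the Picard number is at most $b_2-3$. When it holds, $X_z$ is generic for all $z$ outside a countable union of proper analytic subsets of $Z$.

**Theorem 3.1.** *Assume that $X$ is generic, and let $M$ be any irreducible component of $\mathfrak M$.*

*(i) The variety $N$ has even dimension $2m$, and $\tau$ is non-degenerate at every smooth point. Thus $N$ is a projective symplectic variety.*

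*(ii) Every irreducible component of $N\setminus M^\nu$ has even dimension. In particular the boundary contains no divisor.*

*(iii) For every model there is a constant $c>0$ such that*
$$\int_Y\mu_Y(\alpha)^{2m}=c\,q(\alpha)^m\qquad\text{for all }\alpha\in H^2(X,\mathbf C).$$

The proof rests on two lemmas, in which $X$ need not be generic. Call an automorphism $g$ of $X$ *adapted* to a plane $L\subset NS$ containing $h$ if:

* $g^*$ is the identity on $L^\perp$;
* $g^*$ acts on $L$ with real eigenvalues $\theta,\theta^{-1}$, where $\theta>1$;
* $g^*h$ lies in the chamber of $h$.

**Lemma 3.2.** *Suppose that $X$ has an automorphism $g$ adapted to $L$. Then $N$ has even dimension $2m$, and every component of $N\setminus M^\nu$ has even dimension. The polynomial $\mu(\alpha)^{2m}$ on $L$ is a positive multiple of $q(\alpha)^m$. The form $\tau^m$ is either identically zero or nowhere zero on $N_{\rm reg}$.*

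*Proof.* The group ${\rm Cl}(X)/r\,{\rm Pic}(X)$ is finite. After replacing $g$ by a power, there is therefore a line bundle $A$ such that $E\mapsto g^*E\otimes A$ preserves the chosen determinant. This operation preserves $r$, $\delta$ and reflexivity, and by Lemma 1.2 it preserves stability. So it is an automorphism of $\mathfrak M$. Passing to a further power, we get an automorphism $\gamma$ of $M$.

If $(Y,\mathcal E)$ is a model, then so is $(Y,g^*\mathcal E\otimes A)$, and the latter has associated map $\mu_Y\circ(g^*)^{-1}$. By Proposition 2.4, $\gamma$ extends to an automorphism of $N$ with
$$\gamma^*\mu(g^*\alpha)=\mu(\alpha),\qquad\gamma^*\tau=\tau.$$

Write $h=h_++h_-$, where $g^*h_\pm=\theta^{\pm1}h_\pm$. Both eigenvectors are isotropic. Let $S\subset N$ be an irreducible subvariety of dimension $k$ preserved by a power of $\gamma$. Intersection numbers on $S$ are invariant under this power, so
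$$\mu(h_+)^i\,\mu(h_-)^{k-i}\cdot S=0\qquad\text{unless }2i=k.$$
But $\mu(h)^k\cdot S>0$, because $\mu(h)$ is ample. Hence $k$ is even.

Taking $S=N$ gives the assertions about $\dim N$ and about the polynomial. Next take for $S$ a component of the boundary. Finally, if $\tau^m\neq0$, then $\gamma$ permutes the components of its divisor of zeroes. These would have odd dimension, so there are none. ∎

To find such automorphisms we use three results, valid for all projective locally trivial deformations of $X$.

(a) The monodromy group has finite index in the orthogonal group of $H^2(X,\mathbf Z)/\text{torsion}$ ([BL], Theorem 1.1).

(b) A monodromy operator which preserves the Hodge structure, and takes some ample class to an ample class, is induced by an automorphism. This is the Hodge-theoretic Torelli theorem of [LMP].

(c) The ample cone is a connected component of the complement, in the positive cone, of a collection of hyperplanes $\xi^\perp$. Here the $\xi$ are integral divisor classes with $-W'\le q(\xi)<0$, and $W'$ depends only on the deformation type. See [LMP], §7, in particular Proposition 7.7 and its proof. For manifolds the bound is due to Amerik and Verbitsky.

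**Lemma 3.3.** *Assume $\dim Z\ge1$. However small $Z$ is, there is a Zariski-dense set of vectors $e\in T$ with the following property. For some $z\in Z$, the class $h$ lies in a chamber of $X_z$, and $X_z$ has an automorphism adapted to $L=\langle h,e\rangle$.*

*Proof.* We may assume that $h$ is ample on every $X_z$. Put $W''=\max(W,W')$, and let $\Lambda_1$ be the orthogonal projection of $\Lambda$ to $\mathbf Qh\oplus T$. The form $q$ takes only finitely many values in $[-W'',0)$ on $\Lambda_1$, say $-a_1,\dots,-a_s$.

Choose a prime $p\equiv3\pmod4$, not dividing the discriminant of the lattice $T_{\mathbf Z}$, such that $q(h),a_1,\dots,a_s$ are all non-zero squares mod $p$. By quadratic reciprocity, it suffices to take a large prime congruent to $-1$ modulo a sufficiently divisible integer.

Since $\dim T\ge3$, the form $q$ is isotropic on $T_{\mathbf Z}/p$. So there is an $e_0\in T_{\mathbf Z}$ such that $p$ divides $q(e_0)$ exactly once. Let $U\subset T_{\mathbf R}$ be a small open cone around a non-zero class of type $(1,1)$. For $e\in U$ we have $q(e)<0$, and $e^\perp$ meets $Z$. The integral vectors $e\in U$ congruent to $e_0$ mod $p^2$ are Zariski-dense in $T$. Fix one of them.

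The two terms of
$$q(xh+ye)=q(h)x^2+q(e)y^2$$
have $p$-adic valuations of different parity. So $q$ is anisotropic on $L$, and those of its values which are $p$-adic units are squares mod $p$. In particular $L$ represents none of the numbers $-a_i$.

Take $z\in Z\cap e^\perp$ very general, so that $NS(X_z)=NS\oplus\mathbf Qe$. Let $\xi\in\Lambda\cap NS(X_z)$ satisfy $-W''\le q(\xi)<0$. Write
$$\xi=\xi_1+\xi_2,\qquad \xi_1\in L,\quad \xi_2\in NS\cap h^\perp.$$
Then $\xi_1\in\Lambda_1$, and $q(\xi_1)\ge q(\xi)\ge-W''$ because $q(\xi_2)\le0$. By the previous paragraph there are only two possibilities.

* $q(\xi_1)>0$. Then $\xi^\perp$ misses the positive cone of $L$.
* $\xi_1=0$. Then $\xi\in NS\cap h^\perp$. Such a class defines no wall in the sense of §1, since $h$ lies in a chamber of $X$. It defines none of the hyperplanes in (c), since $h$ is ample on $X_z$.

Thus the whole positive cone of $L$ is ample on $X_z$ and lies in a single chamber.

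By Pell's equation, an anisotropic indefinite lattice of rank two has an isometry of infinite order. Extend such an isometry of $L$ by the identity on $L^\perp$. A power of it has positive eigenvalues, preserves the integral lattice, and by (a) is a monodromy operator. It fixes the period of $X_z$, and it takes $h$ to an ample class in the same chamber. By (b) it comes from an automorphism. ∎

*Proof of Theorem 3.1.* The point $[X]\in V$ embeds the function field of $V$ over $\overline{\mathbf Q}$ in $\mathbf C$. Let $k\subset\mathbf C$ be its algebraic closure. The component $M$, a model $(Y,\mathcal E)$, the morphism $Y\to N$, the boundary of $N$, and the forms $\sigma$ and $\tau$ up to scale can all be defined over $k$. So they spread out over an étale neighborhood of $[X]$ in $V$, and hence over $Z$ after shrinking.

Constructible properties of these data hold on all the fibres. In particular $M_z$ is an irreducible component of the moduli space on $X_z$, and $(Y_z,\mathcal E_z)$ is a model of it. When $h$ lies in a chamber of $X_z$, the characterization in Proposition 2.4 shows that $N_z$ is its compactification. The polynomial
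$$\Phi(\alpha)=\int_{Y_z}\mu_{Y_z}(\alpha)^{\dim M}$$
is topological, and so is independent of $z$.

Apply Lemma 3.2 on the fibres supplied by Lemma 3.3. This shows that $\dim M=2m$ is even, and it proves (ii). It also shows that
$$\Phi(xh+e)=c_h\,q(xh+e)^m,\qquad c_h=\Phi(h)/q(h)^m>0,$$
for all $x$ and for a Zariski-dense set of $e\in T$. The identity therefore holds for all $e\in T_{\mathbf C}$.

We may repeat the argument, with the same model and a smaller $Z$, for any other rational class of $\mathcal C$. Setting $x=0$ shows that $c_h$ does not depend on the class chosen. Since these classes are Zariski-dense in $NS$, we obtain (iii) for this model. The same then holds for any other model $Y_1$. Indeed, on a common cover the two maps $\mu$ agree on $NS$ and on $\sigma$ by Lemma 2.1, and hence on the irreducible Hodge structure $T$.

Taking $\alpha=\sigma+\bar\sigma$ in (iii) gives
$$\binom{2m}m\int_Y\phi^*(\tau^m\wedge\bar\tau^m)=c\,q(\sigma+\bar\sigma)^m>0.$$
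So $\tau^m\ne0$, and likewise $\tau_z^m\neq0$ for every $z$. If $\tau^m$ vanished at a smooth point of $N$, it would vanish along a divisor. This divisor would spread out to the fibres $N_z$, contradicting Lemma 3.2. Lastly, $\tau$ is closed because it is holomorphic on a projective resolution. ∎

**Remark 3.4.** By (iii), $\mu_Y$ is injective when $m>0$. Take a model dominating a resolution $\tilde N$ of $N$. Then the image of $\mu_Y$ lies in the pull-back of $H^2(\tilde N,\mathbf Q)$, since this is true of $\mu_Y(NS)$ and of $\mu_Y(\sigma)$. If $m=1$, we may take $\tilde N$ to be a $K3$ or abelian surface. So a generic $X$ with $b_2(X)>22$ has no components $M$ of dimension one, two or three.

## §4. Integrable Systems

Moduli spaces of sheaves on an elliptic $K3$ surface are fibred by spectral data. The Fujiki relation of Theorem 3.1 gives the analogous statement in any dimension, with no need for a dual fibration or a Fourier transform.

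**Theorem 4.1.** *Assume that $X$ is generic and has a Lagrangian fibration for which $\mathcal C$ is suitable. Then for every component $M$ there is a surjective morphism $N\to B$, with connected fibres, onto a normal projective variety of dimension $m$. Its general fibre is a Lagrangian abelian variety.*

*Proof.* Take the Galois model $Y$ from the proof of Proposition 2.4. By Lemma 2.2, the class $\mu_Y(\ell)$ defines a contraction $Y\to B'$. This contraction is $\Gamma$-equivariant by Lemma 2.1, and it factors through $N'$ by (2.5). We obtain a morphism $N\to B=B'/\Gamma$ with connected fibres.

By Theorem 3.1(iii),
$$\int_Y\mu_Y(t\ell+h+u\sigma+v\bar\sigma)^{2m}=c\,\big(2t\,q(\ell,h)+q(h)+2uv\,q(\sigma,\bar\sigma)\big)^m.$$
For $u=v=0$ the right side has degree exactly $m$ in $t$. Thus $\mu_Y(\ell)$ has numerical dimension $m$, and $\dim B=m$.

Let $F$ be a general fibre of $Y\to B'$. We claim that $\phi^*\tau$ vanishes on $F$. This is clear if $m\le1$. If $m\ge2$, the vanishing of the coefficient of $t^muv$ says that
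$$\int_F\phi^*(\tau\wedge\bar\tau)\wedge\mu_Y(h)^{m-2}=0.$$
Represent $\mu_Y(h)$ by a multiple of the pull-back of a Fubini–Study form on $N$. This form is semi-positive, and it is positive on a dense open subset of $F$. The integrand is then non-negative, and its vanishing proves the claim.

So a general fibre $A$ of $N\to B$ is Lagrangian. Like $N$, it has canonical singularities. The Hamiltonian vector fields of local coordinates on $B$ trivialize its tangent bundle outside codimension two, so its tangent sheaf is free. By the Lipman–Zariski theorem for klt varieties [GKKP], $A$ is smooth. A smooth projective variety with trivial tangent bundle is an abelian variety. ∎

## §5. Deforming the Sheaves

By genericity, the sheaves in $M$ follow $X$ along $Z$. The automorphisms of §3 carry $Z$ to infinitely many other submanifolds of $D$, and this forces the sheaves to move in the remaining directions as well. These include the non-algebraic directions.

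**Theorem 5.1.** *Assume that $X$ is generic and that $q(c_1,h)=0$, where $c_1$ is the first Chern class of the sheaves in $M$. Let $E\in M$ lie on no other component of $\mathfrak M$. Then $E$ deforms to $X_z$ for every $z\in D\cap c_1^\perp$ close to $[\sigma]$.*

In particular, if $c_1=0$ then $E$ follows all small locally trivial deformations of $X$. When the Picard number is at least two, the condition $q(c_1,h)=0$ can always be arranged, by tensoring with a line bundle and moving $h$ inside its chamber.

*Proof.* Let $\mathcal S\to D$ be the analytic moduli space of simple sheaves on the fibres of the universal deformation [ST], [KO]. Equivalently, it parametrizes simple sheaves with compact support on the total space. Its central fibre has dimension $2m$ at $E$. Choose $2m$ functions near $E$ which cut out this point in the central fibre, and let $\mathcal S'$ be their common zero locus. After shrinking, $\mathcal S'\to D$ is finite, so its image $\Omega$ is a closed analytic set. We must show that $\Omega\supset D\cap c_1^\perp$.

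Let $\mathcal M\to Z$ be the family of the components $M_z$. It has pure dimension $2m+\dim Z$. Thus $\mathcal M\cap\mathcal S'$ has dimension at least $\dim Z$ at $E$, and it maps onto a neighborhood of $[\sigma]$ in $Z$. Choose $e,z,g$ as in Lemma 3.3, with $z$ in this neighborhood, and pick $E_z\in M_z\cap\mathcal S'$.

Since $c_1\perp L$, we may replace $g$ by a power which fixes the determinant and satisfies $g^*M_z=M_z$. The automorphism $g$ extends to the universal deformation of $X_z$. Pulling back $\mathcal M$ by $g^j$ gives a family of pure dimension $2m+\dim Z$ over the germ $(g^*)^j(Z,z)$, with central fibre $M_z$. The same dimension count, now at $E_z$, shows that
$$(g^*)^j(Z,z)\subset\Omega\qquad\text{for all }j\ge0. \tag{5.2}$$

Write $g^*=\exp(t_0R)$, where $t_0\neq0$ is real and
$$R(x)=q(e,x)\,h-q(h,x)\,e.$$
The operator $R$ is semisimple, with eigenvalues $0$ and $\pm\kappa$ for some $\kappa>0$. Viewed as a vector field on $D$, it vanishes at $z$.

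Let $u$ be a holomorphic function on $D$ vanishing on $\Omega$. Consider the function $w\mapsto u(\exp(tR)w)$ on $Z$. Each of its Taylor coefficients at $z$ is a Laurent polynomial in $\exp(\kappa t)$. By (5.2) these polynomials vanish at every $t=jt_0$, so they vanish identically. Hence $R^iu$ vanishes to infinite order at $z$ along $Z$, and so on all of $Z$. In particular
$$(R^iu)([\sigma])=0\qquad\text{for all }i\ge0.$$

The left side is a polynomial in $(h,e)$. It vanishes for every rational $h\in\mathcal C\cap c_1^\perp$ and, given $h$, for a Zariski-dense set of $e$. So it vanishes for all $h\in NS_{\mathbf C}\cap c_1^\perp$ and all $e\in T_{\mathbf C}$. It follows that $u(\exp(R)[\sigma])=0$ whenever $R$ is small and of this form.

Now take $e$ in a bounded open subset of the quadric $\{q(e)=0,\ q(e,\sigma)=1\}$ in $T_{\mathbf C}$, which has dimension $\dim T-2$. Take $h$ small. Then
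$$\exp(R)\,\sigma=\sigma+h-\tfrac12q(h)\,e.$$
The resulting map $(h,e)\mapsto[\exp(R)\sigma]$ is injective where $q(h)\neq0$. Indeed, the pairing of this vector with $\sigma$ is $-\frac12$ times the square of its $NS$-component, and this relation fixes the scale. The source has the same dimension as $D\cap c_1^\perp$, so the image contains an open set. Therefore $u$ vanishes on $D\cap c_1^\perp$, which we may take connected. ∎

## §6. Concluding Remarks and Open Questions

Our results fall short of the theory for $K3$ surfaces in two ways.

First, $X$ is assumed generic. The method says nothing about a component of $\mathfrak M$ that exists only over a proper subvariety of $Z$. If that subvariety has positive dimension, it still meets many hyperplanes $e^\perp$. The difficulty is that the Picard number may jump by more than one there, creating new walls. It would be interesting to control these jumps, and so to prove Theorem 3.1 for every $X$ not defined over a number field.

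Second, we do not claim that $N$ is irreducible in the sense of the Beauville–Bogomolov decomposition, or that it has a symplectic resolution. The latter fails already on $K3$ surfaces, for most non-primitive Mukai vectors. Which symplectic varieties arise? When $N$ is primitive, its $\mathbf Q$-factorial terminalization is again a variety of the kind considered here, and one can try to iterate the construction.

The sheaves with Lagrangian support that are discussed in [DEL] lie outside our argument, since their classes typically depend on the polarization and are moved by the automorphisms of §3. Still, Theorem 4.1 suggests a question in the spirit of that paper. Which of the integrable systems $N\to B$ have a fibre playing the role of the nilpotent cone, near which they degenerate to a system of Hitchin type?
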